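\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Ancient cylindrical flows with fully nonlinear speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bamler-Lai recently classified the ancient asymptotically cylindrical mean curvature flows, and Choi-Haslhofer gave a short proof for fast and slow convergence. We prove the classification, for fast, slow and mixed convergence, for every flow whose speed is a Lipschitz, monotone and one-homogeneous function of the principal curvatures that is smooth and strictly monotone at the cylinder. Specifically, we show that any ancient asymptotically cylindrical viscosity solution moves monotonically, is rotationally symmetric, and is up to Euclidean factors a cylinder, a bowl, an oval or an oval-bowl. Moreover, it is determined by finitely many explicit parameters. We assume neither convexity nor noncollapsing of the solution, and no concavity of the speed. The main new tool is a localized comparison principle for arrival time functions.
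\end{abstract}

\maketitle

\section{Introduction}

The ancient mean curvature flows that look like a round cylinder far back in time have recently been classified by Bamler-Lai \cite{BL1,BL2}. Working with unit-regular integral Brakke flows in $\R^{n+1}$, they obtained:

\begin{theorem}[Bamler-Lai]\label{thm_BL}
Up to Euclidean factors, an ancient mean curvature flow whose tangent flow at $-\infty$ is a round cylinder of multiplicity one is the cylinder itself, a translating bowl, an ancient oval, or a translating oval-bowl.
\end{theorem}

They also parametrized these solutions and deduced the mean-convex neighborhood conjecture. Earlier results covered necks \cite{ADS1,ADS2,BC,CHH,CHHW} and noncollapsed flows in $\R^4$ \cite{CHH_tr,CH_r4}; see also \cite{DuZhu,CDZ}. The three nontrivial solutions correspond to fast, slow and mixed convergence to the cylinder, and Choi-Haslhofer \cite{CH} found a short proof in the first two cases.

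These proofs use tools that are special to the mean curvature flow, such as Huisken's monotonicity formula, Brakke's regularity theorem or pseudolocality. For fully nonlinear flows, like the one of Brendle-Huisken \cite{BH}, much less is known. Bowls and ovals have been constructed in \cite{Ren,LZ,RS}. The closest classification that we know of is due to Cogo, Lynch and Vi\v{c}\'anek Mart\'inez \cite{CLV}. For convex or concave speeds with an inverse-concavity property, they proved that a noncompact ancient solution that is convex, noncollapsed and uniformly two-convex is a cylinder or a bowl. They conjectured that the oval is unique as well.

In this paper we extend the classification, in all three cases, to general speeds and to viscosity solutions. Fix $1\leq k\leq n-1$, set $m=n-k$, and write $x=(y,z)\in\R^k\times\R^{m+1}$ and $s=|z|$. We call $f:\R^n\to\R$ \emph{admissible} if it is symmetric, Lipschitz, nondecreasing in each variable and positively one-homogeneous, and if it is smooth near $\kappa^0=(0^k,1^m)$ with
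\begin{equation}
f(\kappa^0)=1,\qquad a:=\partial_1f(\kappa^0)>0.
\end{equation}
Up to normalization, examples include $H+c|A|$ for $|c|<1$, the quotients $\sigma_j/\sigma_{j-1}$ for $j\leq m$, and for $k=1$ the two-harmonic mean from \cite{BH}. The last two are extended by zero outside their natural cones. We call $f$ \emph{inverse-concave} if $1/f(\kappa_1^{-1},\ldots,\kappa_n^{-1})$ is concave on the positive cone.

Evaluating $f$ on the eigenvalues of quadratic forms, the level set equation for inward motion with speed $f$ is
\begin{equation}\label{eq_lsf}
\Phi_t+G(\nabla\Phi,D^2\Phi)=0,\qquad G(p,X)=f(-X|_{p^\perp}).
\end{equation}
An \emph{ancient weak flow} is a family $M_t=K_t\setminus U_t$, $t\in\R$, where $\mathcal U\subseteq\mathcal K$ are an open and a closed subset of space-time whose indicator functions are a viscosity supersolution and subsolution of \eqref{eq_lsf}, respectively. This includes level set flows, fattening or not, and smooth embedded flows, continued by the level set flow after their final time. We call the flow \emph{asymptotically cylindrical} if every sequence of parabolic blowdowns has a subsequence that converges for $t<0$, locally smoothly and with multiplicity one, to a rotation of $\{s^2=-2t\}$, with $\mathcal U$ on the inside and the complement of $\mathcal K$ on the outside.

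\begin{theorem}[classification]\label{thm_main}
For any admissible speed, any ancient asymptotically cylindrical weak flow is given by $M_t=\{v=t\}$ for a locally Lipschitz function $v:\R^{n+1}\to\R$. After a rigid motion there are $0\leq\ell\leq k$ and $b\in\R^{k-\ell}$ such that, with $y=(y',y'')\in\R^\ell\times\R^{k-\ell}$, we have $v=b\cdot y''+\bar v(y',s)$, where
\begin{equation}\label{eq_asympt}
\bar v=-\frac{s^2}{2}-\frac{|y'|^2-a\ell s^2}{4a\log r}+o\Big(\frac{r^2}{\log r}\Big)\quad\textrm{as } r=|(y',z)|\to\infty.
\end{equation}
If the speed is inverse-concave, then $v$ is concave. In particular, the flow is then convex.
\end{theorem}

For $\ell=0$ (fast convergence) the flow is the cylinder if $b=0$, and is $\R^{k-1}$ times a rotationally symmetric translator, the bowl, if $b\neq0$. For $\ell=k$ (slow convergence) it is a compact oval. For $0<\ell<k$ (mixed convergence) it is $\R^{k-\ell}$ times an oval if $b=0$, and $\R^{k-\ell-1}$ times a translating oval-bowl if $b\neq0$. For the mean curvature this recovers Theorem \ref{thm_BL}, and hence the main theorem of \cite{CH}; see Remark \ref{rem_brakke}.

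\begin{theorem}[uniqueness]\label{thm_unique}
If $v$ and $\tilde v$ are as in Theorem \ref{thm_main}, with the same $\ell$ and $b$, then there is a symmetric $\ell\times\ell$ matrix $\mathsf B$ such that locally uniformly
\begin{equation}\label{eq_invariant}
\lim_{r\to\infty}\frac{(\log r)^2}{r^2}(v-\tilde v)(rx)=y'\cdot\mathsf By'-as^2\tr\mathsf B.
\end{equation}
The two flows agree up to a space-time translation if and only if $\mathsf B=0$.
\end{theorem}

The matrix $\mathsf B$ plays the role of the difference of the invariants $\mathsf Q$ from \cite{BL1}. For necks, we obtain the uniqueness conjectured in \cite[Conjecture 1.4]{CLV} within the asymptotically cylindrical class:

\begin{corollary}[necks]\label{cor_necks}
Let $k=1$. Up to rigid motion, time shift and parabolic dilation, an admissible speed has at most three ancient asymptotically cylindrical weak flows: the cylinder, one bowl and one oval.
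\end{corollary}

For general speeds we do not prove that all parameter values occur, that the solutions are smooth at their tips, or that finite time singularities have mean-convex neighborhoods. For the mean curvature all this is in \cite{BL1,BL2}.

Our proof treats the three cases at once. The last and first time at which the flow passes through a point are a subsolution and a supersolution of the arrival time equation. We approximate them by rotationally symmetric solutions, improving the approximation from each scale to the next smaller one.\footnote{Comparison with a best fitting solution goes back to \cite{CHH_tr} and is central in \cite{BL1,BL2,CH}. The iteration is an improvement of flatness in the style of \cite{Savin}.} The difficulty is to linearize near the axis, where we have no regularity. For this we prove a localized comparison principle, Lemma \ref{lem_comp}, which only needs a Lipschitz bound but loses a factor $|\log\delta|^{1/2}$ at accuracy $\delta$. If the flow is $\eps$-close to a cylinder, then the uncontrolled region has width $o(\eps^{1/2})$. We can therefore linearize whenever $\delta\geq e^{-\Lambda/\eps}$, for any fixed $\Lambda$. This takes the place of the leading mode condition and the induction over thresholds in \cite{BL2}. Finally, the ODE for the quadratic mode, familiar from \cite{ADS1,DuZhu,BL1}, gives $\eps\leq C/\log r$ at scale $r$. Hence every polynomially small difference can be linearized, and the classification follows.

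\section{Comparison estimates for arrival time functions}

In this section we study the arrival time equation
\begin{equation}\label{eq_at}
G(\nabla v,D^2v)=1,
\end{equation}
which says that $v-t$ solves \eqref{eq_lsf}. The shrinking cylinder corresponds to $v_0=-s^2/2$. Subsolutions are upper semicontinuous and may take the value $-\infty$, and similarly for supersolutions. If the gradient of a test function vanishes, then the inequality is only required for some hyperplane in place of $p^\perp$. For subsolutions such test functions can be ignored \cite{BG}. A supersolution cannot be touched from below by a function with small Hessian.

We freely use stability, Perron's method, the theorem on sums and the comparison principle \cite{CIL,Giga}. Comparison holds for \eqref{eq_at} on bounded domains, since multiplying a subsolution by a constant in $(0,1)$ makes it strict. Unless indicated otherwise, constants depend only on $f$.

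\subsection{Two maximum principles}

We need two elementary facts. First, $A\geq A'-cI$ with $c\geq0$ implies $f(A)\geq f(A')-Cc$. Second, suppose $p$ and $q$ make an angle $\theta<\pi/2$, set $e=q/|q|$, and let $T$ be the rotation in their plane that takes $p/|p|$ to $e$. Then unit vectors $\xi\perp p$ satisfy
\begin{equation}\label{eq_rot}
|\xi\cdot e|\leq\theta,\qquad|\xi-(\xi\cdot e)e-T\xi|\leq\theta^2.
\end{equation}

\begin{lemma}[localized comparison]\label{lem_comp}
Let $u$ be a subsolution and $v$ a supersolution in a bounded convex domain $\Omega$, semicontinuous up to the boundary. Suppose one of them is $L$-Lipschitz, where $L\leq1$. Let $|\nabla\psi|+|D^2\psi|\leq\mu\leq\min\{L,1/C\}$, and set $d_0=C\mu|\log\mu|^{1/2}$. Then
\begin{equation}
\max_{\overline\Omega}\,(u-v-\psi)\leq\sup_{\dist(\cdot,\partial\Omega)\leq d_0}(u-v-\psi)+2Ld_0.
\end{equation}
\end{lemma}

\begin{proof}
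Set $d_1=K\mu$ and $g(d)=c_1d_1^2(e^{d^2/d_1^2}-1)$, where we first choose $c_1$ small and then $K$ large. Let $(x,x')$ maximize
\[
u(x)-v(x')-\psi(x)-g(|x-x'|)
\]
over $\overline\Omega\times\overline\Omega$, and set $d=|x-x'|$. Moving the argument of the Lipschitz function along the segment between $x$ and $x'$ shows that $g'(d)\leq2L$, and hence $d\leq d_0$. If $x$ or $x'$ lies on $\partial\Omega$, then the assertion follows.

Suppose both points are interior. Up to a constant, $-g(|x-\cdot|)$ touches $v$ from below at $x'$. If $d\leq d_1$, then its Hessian is bounded by $Cc_1$, which is impossible. Thus $d>d_1$. Note that $\omega:=d/g'(d)\leq1/(2c_1)$. Set $q=g'(d)(x-x')/d$ and $p=q+\nabla\psi(x)$. Their angle satisfies $\theta\leq2\mu/g'(d)\leq2\omega/K$. Since $g'(d)\leq2$ and $g''(d)\leq3dg'(d)/d_1^2$, we also have
\[
\mu\leq2\omega/K,\qquad g''(d)\theta^2\leq12\omega/K^2.
\]
The theorem on sums gives $X,Y$ with $G(p,X)\leq1\leq G(q,Y)$, together with a matrix inequality. We evaluate the latter on a unit vector $\xi\perp p$ and on $\zeta=(1+\sigma)T\xi$, where $\sigma>0$. By \eqref{eq_rot}, up to an arbitrarily small error,
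\[
X(\xi,\xi)-Y(\zeta,\zeta)\leq\frac{(\sigma+\theta^2)^2}{\omega}+g''(d)\theta^2+\mu\leq\frac{2\sigma^2}{\omega}+\frac{C\omega}{K}.
\]
By homogeneity of $f$ this yields $(1+\sigma)^2\leq1+C\sigma^2/\omega+C\omega/K$. Taking $\sigma$ to be a small multiple of $\omega$, and $K$ large, gives a contradiction.
\end{proof}

The next lemma is a version of Ilmanen's localized avoidance principle.

\begin{lemma}[gradient estimate]\label{lem_grad}
Let $v$ be a continuous solution near $\overline B_R(x_0)$, and let $t_0<v(x_0)\leq t_0+R^2/C$. If $v$ is $C^1$ with $|\nabla v|\leq L$ near $\{v=t_0\}\cap\overline B_R(x_0)$, then $v$ is $5L$-Lipschitz near $x_0$.
\end{lemma}

\begin{proof}
For small $h>0$ consider the solution $\Phi=\min\{1,\max\{0,(v-t)/h\}\}$ of \eqref{eq_lsf}, and set
\[
\psi=1-\frac{|x-x_0|^2+K(t-t_0)}{R^2},\qquad\phi=\frac hL\psi^2,\qquad\Theta=\frac{|x-x'|}{\phi(x,t)}.
\]
We claim that $\Phi(x,t)-\Phi(x',t)\leq\Theta$ whenever $t\geq t_0$, $\psi(x,t)>0$ and $x'\in\overline B_R(x_0)$. Evaluating at $t=v(x_0)-h/2$ then proves the lemma.

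The claim holds at $t=t_0$. If it fails, then by continuity of $\Phi$ the difference of the two sides has a positive interior maximum, at which $0<d:=|x-x'|<\phi$. Set $e=(x-x')/d$, $q=e/\phi$ and $p=q-d\nabla\phi/\phi^2$. Their angle satisfies $\theta\leq2d|\nabla\phi|/\phi$. The parabolic theorem on sums gives $X,Y$ with $\Theta_t\leq G(q,Y)-G(p,X)$. For unit vectors $\xi\perp p$ we have $\xi\cdot e=d\,\xi\cdot\nabla\phi/\phi$, so in the Hessian of $\Theta$ in the direction $(\xi,T\xi)$ the terms containing $\nabla\phi$ cancel. Hence, for small $h$ and up to an arbitrarily small error,
\[
X(\xi,\xi)-Y(T\xi,T\xi)\leq\frac{\theta^4}{d\phi}-\frac{d}{\phi^2}D^2\phi(\xi,\xi)\leq\frac{5dh\psi}{\phi^2LR^2}.
\]
Since $\Theta_t=2Kdh\psi/(\phi^2LR^2)$, this is impossible for large $K$.
\end{proof}

\subsection{Capsules}

A \emph{capsule} is a continuous function $v$ on $\R^{n+1}$ that solves \eqref{eq_at} in a bounded open set $D$, is constant outside $D$, and for some $\Lambda<\infty$ satisfies
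\begin{equation}\label{eq_refl}
v(\tilde y,\tilde z)\geq v(y,z)\quad\textrm{ whenever }\quad|\tilde z|^2+\Lambda|\tilde y-y|\leq|z|^2.
\end{equation}
In particular, $v$ depends only on $(y,s)$. Its axis is $\{s=0\}$, and capsules with other axes are obtained by rigid motions. We call a function on an open set \emph{regular} if it is a locally uniform limit of capsules with axis $\{s=0\}$ whose domains eventually contain each compact subset.

\begin{lemma}[existence of capsules]\label{lem_caps}
Suppose $D$ is bounded and open, $1_D$ satisfies \eqref{eq_refl}, and there is a supersolution in $C(\overline D)$ that is positive in $D$ and vanishes on $\partial D$. Then the solution in $D$ with constant boundary values is a capsule. Moreover, $v_0$ is regular.
\end{lemma}

\begin{proof}
Perron's method gives a continuous solution $v$, which is larger than its boundary value in $D$. We extend it by this value and argue by reflection, as in \cite{CG}. Let $x\in D$ and $\tilde x\neq x$ satisfy the condition in \eqref{eq_refl} with a large constant $\Lambda'$, and let $\xi\mapsto\xi^*$ be the reflection that exchanges them. If $\xi\in D$ lies on the same side of the mirror as $x$, then for some $\lambda\geq0$ we have
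\[
\xi-\xi^*=\lambda(x-\tilde x),\qquad|\xi|^2-|\xi^*|^2=\lambda(|x|^2-|\tilde x|^2).
\]
All four points lie in a fixed bounded set, so $|\xi_z|^2-|\xi_z^*|^2\geq(\Lambda'-C_D)|\xi_y-\xi_y^*|$. Hence $\xi^*\in D$ if $\Lambda'$ is large enough. Comparison in this part of $D$ gives $v(\xi)\leq v(\xi^*)$, which proves \eqref{eq_refl}.

Now let $D=\{s^2+\mu^2|y|^2<1\}$, with boundary value $-1/2$. By interlacing of eigenvalues, $-(s^2+\mu^2|y|^2)/2$ is a supersolution, so we get a capsule $v_\mu\leq v_0$. Lemma \ref{lem_comp} in $D\cap\{|y|<\mu^{-1/2}\}$, with $\psi=(\mu+\mu|y|^2)^{1/2}$, gives $v_0-v_\mu\leq\psi+o(1)$ as $\mu\to0$. Thus $v_\mu\to v_0$ in $\{s<1\}$, and by scaling $v_0$ is regular.
\end{proof}

\begin{lemma}[regularity]\label{lem_reg}
For all small $\sigma>0$ there is an $\eps_\sigma>0$ with the following property. If $v$ is regular in $B_1$ and $\osc_{B_1}(v-v_0)\leq\eps\leq\eps_\sigma$, then
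\begin{align*}
|D^i(v-v_0)|&\leq C_{\sigma,i}\,\eps&&\textrm{in }B_{1-\sigma}\cap\{s\geq\sigma\}\textrm{ for all }i\geq1,\\
|\nabla v|&\leq C\sigma&&\textrm{in }B_{1/2}\cap\{s\leq\sigma\}.
\end{align*}
\end{lemma}

\begin{proof}
We may assume that $v$ is a capsule. It is strictly decreasing in $s$ in its domain, since otherwise by \eqref{eq_refl} it would be constant on an open set. So its level sets are graphs $s=\varphi(y,t)$, where $\varphi$ is a continuous viscosity solution of
\begin{equation}\label{eq_graph}
-\varphi\varphi_t=f\big((-\varphi\,\gamma D^2\varphi\,\gamma)\oplus I_m\big),\qquad\gamma=(I+\nabla\varphi\otimes\nabla\varphi)^{-1/2}.
\end{equation}
We apply the small perturbation theorem \cite[Corollary 1.2]{YuWang}. It concerns viscosity solutions of a parabolic equation that are sufficiently close in $L^\infty$ to a smooth solution, near whose $2$-jets the equation is smooth and uniformly parabolic. Such solutions satisfy interior $C^{2,\alpha}$-bounds and are $C^2$-close to the smooth one. Together with Schauder estimates this gives the first assertion. The second follows from Lemma \ref{lem_grad}, with $t_0=v(0)-2\sigma^2$ and $R=C\sigma$.
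\end{proof}

\subsection{Linearization up to the axis}

The linearization of $-G$ at $v_0$ is
\[
\mathcal Jw=a\Delta_yw+\frac{1}{ms^2}\Delta_{S^m}w+\frac{w_s}{s}.
\]
A function of $(y,s)$ solves $\mathcal Jw=0$ exactly if it has the form $h(y,-s^2/2)$ with $h_t=a\Delta h$. We call such functions \emph{caloric}, and measure degrees in $x$.

\begin{proposition}[linearization]\label{prop_lin}
Let $v_j$ be regular in $B_1$ with $|v_j-v_0|\leq\eps_j\to0$, and let $\delta_j\to0$ satisfy
\begin{equation}\label{eq_threshold}
\sup_j\eps_j|\log\delta_j|<\infty.
\end{equation}
Let $u_j^+$ be subsolutions and $u_j^-$ supersolutions in $B_1$ with $u_j^+-\delta_j\leq v_j\leq u_j^-+\delta_j$. Suppose that on each compact set disjoint from the axis, $u_j^+$ and $u_j^-$ eventually coincide and converge smoothly to $v_0$. Then, along a subsequence, there is a $w\in C(B_1)$ with $|w|\leq1$ such that
\begin{equation}\label{eq_lin}
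\pm\big((u_j^\pm-v_j)/\delta_j-w\big)\leq o(1)\quad\textrm{ locally uniformly in }B_1,
\end{equation}
with smooth convergence off the axis. Moreover,
\begin{equation}\label{eq_exp}
w=h+z\cdot h_1+O(s^{2+2/m}),
\end{equation}
where $h$ and $h_1$ are caloric and smooth up to the axis. In $B_{1/2}$ their derivatives and the error term obey bounds that depend only on $f$.
\end{proposition}

\begin{proof}
Off the axis the level sets of $u_j^\pm$ and $v_j$ are smooth graphs over the cylinder, whose difference solves a linear parabolic equation. So $(u_j^\pm-v_j)/\delta_j$ subconverges smoothly there to a solution of $\mathcal Jw=0$. Write $w=h+z\cdot h_1+w^\perp$, according to spherical harmonics of degree $0$, $1$ and at least $2$. In terms of $t=-s^2/2$, the functions $h$ and $h_1$ solve the heat equation, and $s^{-4-4/m}\int_{S^m}(w^\perp)^2$ is a subsolution. All three are bounded by a power of $1/|t|$. Away from its pole the heat kernel vanishes to infinite order at short times, so the representation formula with a cutoff shows that they remain locally bounded as $t\to0$. Interior estimates now give \eqref{eq_exp}.

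It remains to prove \eqref{eq_lin} near a point $(y_0,0)$. Fix a small $c_*>0$. Assume for the moment that there are $\eta_j\geq\delta_j^{1/2}$ with $\eta_j^2|\log\delta_j|\to0$ such that in a fixed neighborhood of $(y_0,0)$ we have
\begin{equation}\label{eq_eta}
\begin{aligned}
s^{-1}|\nabla(v_j-v_0)|+|D^2(v_j-v_0)|&\leq c_*&&\textrm{for }s\geq\eta_j,\\
|\nabla v_j|&\leq C\eta_j&&\textrm{for }s\leq3\eta_j.
\end{aligned}
\end{equation}
We drop the index on $\delta$ and $\eta$. For small $\lambda$ let $\Omega=\{|y-y_0|<\lambda,\ s<\lambda^3\}$, and set
\[
\psi=8\lambda^{-2}|y-y_0|^2,\qquad H(s)=K\lambda^{-2}\big(s-|\log\delta|^{1/2}\eta^2/s\big).
\]
Note that $\mathcal JH=H'/s$ and $|D^2H|\leq CH'/s$, and that $\delta H'/s\to0$ uniformly for $s\geq\eta$. By \eqref{eq_eta}, the linearization of $-G$ at the relevant jets differs from $\mathcal J$ by at most $Cc_*(|D^2\cdot|+s^{-1}|\nabla\cdot|)$. Hence, for large $K$, the function $v_j+\delta(\psi-H)$ is a strict classical supersolution in $\Omega\cap\{s>\eta\}$.

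Let $w_j=(u_j^+-v_j)/\delta$, and consider a maximum point of
\[
\Psi=w_j-\psi+H(\max\{s,\eta\})
\]
in $\overline\Omega$. By the above, it is not an interior point with $s>\eta$. Suppose it has $s\leq\eta$. Apply Lemma \ref{lem_comp} in $\Omega\cap\{s<3\eta\}$, with $L=C\eta$ and the function $\delta\psi$. This gives a point within distance $\eta$ of the boundary of this set at which $w_j-\psi$ is smaller by at most $C\lambda^{-2}\eta|\log\delta|^{1/2}$. For large $K$ this loss is less than $H(2\eta)-H(\eta)$. So by maximality the new point has $s<2\eta$, and hence $|y-y_0|\geq\lambda/2$.

In all cases, up to an error $o(1)$, the maximum of $\Psi$ is attained where $s=\lambda^3$ or $|y-y_0|\geq\lambda/2$. On the first set $w_j\to w$, and on the second $w_j-\psi\leq-1$. The oscillation of $H$ on $[\eta,\lambda^3]$ is at most $K\lambda+o(1)$. Thus
\[
\limsup_{j\to\infty}\,\sup_\Omega\,(w_j-\psi)\leq\sup_\Omega w+K\lambda.
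\]
Since $\lambda$ is arbitrary and $w$ is continuous, this proves \eqref{eq_lin} for $u_j^+$. The argument for $u_j^-$ is the same, using the strict subsolution $v_j-\delta(\psi-H)$.

Finally, we verify \eqref{eq_eta}. For $v_j=v_0$ it holds with $\eta_j=\delta_j^{1/2}$, so the proposition is proved in that case. In general, we apply this special case to $u_j^\pm=v_j$, with $\eps_j$ in place of $\delta_j$. It shows that $(v_j-v_0)/\eps_j$ subconverges locally uniformly to a continuous function. Hence, for fixed $c,\sigma>0$ and large $j$, we have $\osc_{B_r(y,0)}(v_j-v_0)\leq cr^2$ for all $y$ near $y_0$ and all small $r\geq\sigma\eps_j^{1/2}$. Indeed, this is trivial for $r^2\geq2\eps_j/c$, and for smaller $r$ the oscillation is $o(\eps_j)$. By Lemma \ref{lem_reg} we get \eqref{eq_eta} with $\eta_j=\max\{\sigma_j\eps_j^{1/2},\delta_j^{1/2}\}$ for some $\sigma_j\to0$. By \eqref{eq_threshold} we have $\eta_j^2|\log\delta_j|\to0$, as required.
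\end{proof}

\begin{lemma}[adjusting a capsule]\label{lem_adjust}
Let $v_j,\eps_j,\delta_j$ be as in Proposition \ref{prop_lin}, where the $v_j$ are capsules whose domains contain $B_1$. Let $\mathsf p=h+z\cdot l(y)$, where $h$ is a caloric polynomial of degree at most two and $l$ is affine, with coefficients bounded by $C$. Then for all small $\varrho$ there are capsules $v_j'$, whose domains contain $B_{2\varrho}$ and whose axes are $O(\delta_j)$-close to $\{s=0\}$, such that
\[
\limsup_{j\to\infty}\,\sup_{B_{2\varrho}}|(v_j'-v_j)/\delta_j-\mathsf p|\leq C\varrho^3.
\]
\end{lemma}

\begin{proof}
Let $\chi(y,s)$ be a cutoff function that is supported in $\{|y|<1/2,\ 3\varrho<s<5\varrho\}$ and equals one near $\{|y|\leq1/4,\ s=4\varrho\}$. Set $V=v_j+\delta_j\chi h$ and $c=-8\varrho^2$. Near the support of $\chi$ we have $v_j\to v_0$ smoothly. Hence $V$ is monotone along a cone of directions in the $(y,s^2)$-coordinates, i.e. it satisfies \eqref{eq_refl}. Moreover, $c+(1\pm C_\varrho\delta_j)(V-c)$ are a supersolution and a subsolution in $D'=\{V>c\}$. Lemma \ref{lem_caps} gives a capsule $v_j''$ with domain $D'$ and boundary value $c$. By comparison, in $D'$ we have
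\[
|v_j''-v_j|\leq C\delta_j,\qquad|v_j''-V|\leq C_\varrho\delta_j(V-c).
\]
Apply Proposition \ref{prop_lin} in balls centered on the axis. It shows that $(v_j''-v_j)/\delta_j$ subconverges locally uniformly in $\{|y|<1/4,\ s<4\varrho\}$ to a caloric function $h'$ with $|h'|\leq C$. The second inequality gives $h'=h$ for $s=4\varrho$. Thus $|h'-h|\leq Ce^{-1/(C\varrho^2)}\leq C\varrho^3$ in $B_{3\varrho}$, by the Gaussian bound for the heat equation.

Finally, choose a Killing field $Z$ with $Z\cdot\nabla v_0=z\cdot l(y)$, and set $v_j'=v_j''\circ\exp(\delta_jZ)$. By Lemma \ref{lem_reg} the Lipschitz constant of $v_j''-v_0$ in $B_{3\varrho}$ tends to zero. Hence $(v_j'-v_j'')/\delta_j\to z\cdot l(y)$ uniformly in $B_{2\varrho}$.
\end{proof}

\section{Spectral analysis for symmetric solutions}

In this section $v$ and $\tilde v$ are regular and vanish at the origin. We say that $v$ is \emph{$\eps$-flat at scale $r$} if $\osc_{B_r}(v-v_0)\leq\eps r^2$. With $\varphi$ as in \eqref{eq_graph}, the renormalized profile
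\[
u(y,\tau)=\tfrac12e^\tau\varphi(e^{-\tau/2}y,-e^{-\tau})^2-1
\]
is the value of $e^\tau(v-v_0)$ on the level set $\{v=-e^{-\tau}\}$. Expanding \eqref{eq_graph} gives
\begin{equation}\label{eq_u}
u_\tau=\mathcal Lu+\mathsf q(D^2u,D^2u)-\tfrac a2|\nabla u|^2+E,\qquad\mathcal L=a\Delta-\tfrac12y\cdot\nabla+1.
\end{equation}
Here $\mathsf q$ is a constant symmetric bilinear form, and $E$ is a smooth function of $(u,\nabla u,D^2u)$ that vanishes to third order.

Let $\nu$ be the probability measure proportional to $e^{-|y|^2/4a}dy$. In $L^2(\nu)$ the Hermite polynomials of degree $i$ are eigenfunctions of $\mathcal L$ with eigenvalue $1-i/2$. Let $\hat u$ be the truncation of $u$ by a standard radial cutoff at a radius $\rho(\tau)$. Let $W$ be the difference of the truncated profiles of $v$ and $\tilde v$, and set
\[
Q=-\int D^2\hat u\,d\nu,\qquad B=Q-\tilde Q,\qquad\beta=\int\nabla W\,d\nu.
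\]

\begin{lemma}[evolution of the modes]\label{lem_modes}
Fix $d\in\{1,2\}$ and $A<\infty$. Let $\eps$ be small and $r=e^{-\tau/2}$. Suppose that for $1\leq\lambda\leq\eps^{-3}$ both solutions are $A\eps$-flat at scale $\lambda r$, and
\[
|v-\tilde v|\leq AS\lambda^{d+1/2}r^2\quad\textrm{in }B_{\lambda r}.
\]
Suppose $\rho$ is comparable to $\eps^{-1/10}$ and $|\rho'|\leq\rho$ on $[\tau-4|\log\eps|,\tau]$. Then at time $\tau$, with constants depending on $A$, we have
\begin{align}
\beta'&=\tfrac12\beta+\tfrac a2(Q+\tilde Q)\beta+O(\eps^2S)&&\textrm{if }d=1,\label{eq_beta}\\
B'&=\tfrac a2\big((Q+\tilde Q)B+B(Q+\tilde Q)\big)+O(\eps^2S)&&\textrm{if }d=2.\label{eq_B}
\end{align}
In particular, the flatness assumption alone implies
\begin{equation}\label{eq_Q}
Q'=aQ^2+O(\eps^3).
\end{equation}
\end{lemma}

\begin{proof}
Consider the time $\tau-\sigma$, where $0\leq\sigma\leq4|\log\eps|$. For $|y|\leq2\rho$, Lemma \ref{lem_reg} bounds $u$, $\tilde u$ and their derivatives by $C\eps(1+|y|)^2$. Schauder estimates for the linear equation satisfied by $u-\tilde u$ then bound $W$ and its derivatives by $CSe^{(d/2-3/4)\sigma}(1+|y|)^3$. The cutoff errors are smaller than any power of $\eps$ times $S$. Hence
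\[
\|(\partial_\tau-\mathcal L)W\|_{L^2(\nu)}\leq C\eps Se^{(d/2-3/4)\sigma}.
\]
Let $\pi_d$ be the projection to polynomials of degree at most $d$. On its kernel $\mathcal L\leq(1-d)/2$, so at time $\tau$ Duhamel's formula gives
\[
\|W-\pi_dW\|_{L^2(\nu)}\leq C\eps S.
\]
Taking $\tilde v=v_0$, $d=2$ and $S=\eps$, this also gives $\|\hat u-\pi_2\hat u\|_{L^2(\nu)}\leq C\eps^2$, and likewise for $\tilde v$.

Now subtract the equations \eqref{eq_u} for $u$ and $\tilde u$, and integrate against the Hermite polynomials of degree $d$. The terms $E$ contribute $O(\eps^2S)$. Integrating by parts, we may replace $W$ by $\pi_dW$ in the bilinear terms, and then the two profiles by their projections under $\pi_2$, at a cost of $O(\eps^2S)$. The $\mathsf q$-term is then constant and drops out. The gradient term gives \eqref{eq_beta} and \eqref{eq_B}. Finally, \eqref{eq_Q} is the case $\tilde v=v_0$.
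\end{proof}

We will also use the following consequence of the pointwise bounds in this proof. If $(v-\tilde v)(r\,\cdot)/(Sr^2)$ converges locally uniformly to $h(y,-s^2/2)$ along a sequence with $\eps\to0$, then $W/S\to h(\cdot,-1)$ in $L^2(\nu)$.

\begin{proposition}[improved flatness]\label{prop_flat}
For every $\theta>0$ there is a $C_0<\infty$ such that the following holds for all sufficiently small $\eps$. If $v$ is $\eps$-flat at all scales between $e^{-C_0/\eps}$ and $e^{C_0/\eps}$, then it is $\theta\eps$-flat at scale one.
\end{proposition}

\begin{proof}
Take $\rho=\eps^{-1/10}$. For $|\tau|\leq C_0/\eps$ we have \eqref{eq_Q}, so the eigenvalues of $Q$ satisfy $q'=aq^2+O(\eps^3)$ almost everywhere. If $|q(0)|\geq4\eps/(aC_0)$, then for small $\eps$ this forces $q$ to blow up, forward or backward, within time $C_0/\eps$. Hence $|Q(0)|\leq C\eps/C_0$.

For any sequence of such solutions with $\eps_j\to0$, Proposition \ref{prop_lin} shows that $(v_j-v_0)/\eps_j$ subconverges locally uniformly on $\R^{n+1}$ to a caloric function $h$ with $|h|\leq|x|^2$. Thus $h=-\tfrac12(y\cdot Q_\infty y-as^2\tr Q_\infty)$, where $Q_\infty=\lim Q_j(0)/\eps_j$. So $\osc_{B_1}h\leq C/C_0$, which implies the assertion.
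\end{proof}

\section{Monotonicity and rotational symmetry}

Throughout this section $(v^+,v^-)$ is a \emph{cylindrical pair}. By this we mean a subsolution and a supersolution of \eqref{eq_at} on $\R^{n+1}$ with the following property. Every sequence $r_j\to\infty$ has a subsequence along which, after a rotation, $v_j^\pm=r_j^{-2}v^\pm(r_j\,\cdot)$ satisfy $\pm(v_j^\pm-v_0)\leq o(1)$ locally uniformly, and on each compact set disjoint from the axis they eventually coincide and converge smoothly to $v_0$.

\begin{lemma}[last and first arrival]\label{lem_pair}
For an ancient asymptotically cylindrical weak flow, the functions
\[
v^+(x)=\sup\{t:x\in K_t\},\qquad v^-(x)=\inf\{t:x\notin U_t\}
\]
form a cylindrical pair with $v^-\leq v^+$.
\end{lemma}

\begin{proof}
If $\phi$ touches $v^+$ from above, then $1+\phi-t$ touches $1_{\mathcal K}$ from above. So $v^+$ is a subsolution, and similarly $v^-$ is a supersolution. By stability and comparison with the shrinking cylinder, every blowdown limit of $\mathcal K$ lies in a rotation of $\{t\leq v_0\}$. Applying this at all large scales, we see for any $\sigma>0$ and large $R$ that $K_t\cap B_R=\emptyset$ for all $t\geq\sigma R^2$. Likewise, $B_R\subset U_t$ for all $t\leq-R^2$. The asymptotic properties now follow from the smooth convergence for $t<0$. The inequality follows from $\mathcal U\subseteq\mathcal K$.
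\end{proof}

We say that a function $v$ \emph{$\delta$-fits at scale $r$} if
\[
v^+-\delta r^2\leq v\leq v^-+\delta r^2\quad\textrm{in }B_r.
\]
Let $\eps(r)$ be the infimum of all $\eps$ such that at every scale $r'\geq r$ some cylinder $c-\tfrac12\dist(\cdot,\Pi)^2$, with $\Pi$ an affine $k$-plane, $\eps$-fits. It decreases to zero as $r\to\infty$. A capsule with axis $\Pi$ is called $\eps$-flat at scale $r$ if its domain contains $B_r$ and $\osc_{B_r}(v+\tfrac12\dist(\cdot,\Pi)^2)\leq\eps r^2$.

\begin{lemma}[persistence of flatness]\label{lem_persist}
Given $A<\infty$, the following holds for all large $r$ and all small $\eps>\eps(r)$. If a capsule is $A\eps$-flat at scale $2r$ and $\eps$-fits at scale $r$, then it is $5\eps$-flat at scale $r$.
\end{lemma}

\begin{proof}
Take counterexamples $v_j$ with $r_j\to\infty$ and $\eps_j\to0$, and rescale $r_j$ to one. After a rotation they are close to $v_0$ on an open set, so their axes converge to $\{s=0\}$. After rigid motions that tend to the identity, the axes are equal to $\{s=0\}$. By Proposition \ref{prop_lin}, for suitable constants $c_j$ the functions $(v_j-v_0-c_j)/\eps_j$ subconverge uniformly near $\overline B_1$ to a function $w$ that is even in $z$.

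Let $Z_j$ be a cylinder that $\eps_j$-fits. On compact subsets of $B_1\setminus\{s=0\}$ we eventually have $v^+=v^-$, and hence $|v_j-Z_j|\leq2\eps_j$. So the polynomials $(Z_j-v_0-c_j)/\eps_j$ subconverge. Their limit is a variation through cylinders, so it has the form $c+z\cdot l(y)$ with $l$ affine, and it differs from $w$ by at most $2$ in $B_1$. Averaging over $z\mapsto-z$ gives $|w-c|\leq2$. Thus $v_j$ is $5\eps_j$-flat for large $j$, a contradiction.
\end{proof}

\begin{proposition}[best fitting capsule]\label{prop_fit}
Given $\Lambda<\infty$, for all large $r$ and all small $\eps>\eps(r)$ there is a capsule that is $5\eps$-flat and $e^{-\Lambda/\eps}$-fits at scale $r$.
\end{proposition}

\begin{proof}
We claim that for a suitable $\varrho>0$ the following holds whenever $R\geq r/\varrho$ and $e^{-\Lambda/\eps}\leq\delta\leq\eps$. If some capsule is $5\eps$-flat and $\delta$-fits at scale $R$, then some capsule is $5\eps$-flat and $(\delta/2)$-fits at scale $\varrho R$. The proposition follows by iterating this from a very large scale $\varrho^{-i}r$, at which a rescaled ellipsoidal capsule from Lemma \ref{lem_caps} is $5\eps$-flat and $\eps$-fits.

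To prove the claim, take counterexamples with $R_j\to\infty$ and $\eps_j\to0$. Rescale $R_j$ to one, and normalize the axes as in the previous proof. Since $\eps_j|\log\delta_j|\leq\Lambda$, Proposition \ref{prop_lin} applies to the rescaled pairs and the given capsules $v_j$. By \eqref{eq_exp} the limit satisfies
\[
|w-\mathsf p|\leq C|x|^{2+\alpha}\quad\textrm{near the origin},\qquad\alpha=\min\{1,2/m\},
\]
with $\mathsf p$ as in Lemma \ref{lem_adjust}. For large $j$, the capsules $v_j'$ from that lemma therefore $C\varrho^\alpha\delta_j$-fit at scale $\varrho$. Fix $\varrho$ with $C\varrho^\alpha\leq1/2$. The $v_j'$ are $C_\varrho\eps_j$-flat at scale $2\varrho$, so by Lemma \ref{lem_persist} they are $5\eps_j$-flat at scale $\varrho$. This contradiction proves the claim.
\end{proof}

\begin{theorem}[symmetric arrival time]\label{thm_sym}
After a rigid motion, there is a regular solution $v$ on $\R^{n+1}$ with $v^+\leq v\leq v^-$ that is $(C/\log r)$-flat at all large scales $r$. Here $C$ may depend on the pair.
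\end{theorem}

\begin{proof}
We first bound $\eps(r)$. Let $r$ be large, let $\eps>\eps(r)$ be small, let $N$ be a power of two comparable to $e^{C_1/\eps}$, and let $r'\geq Nr$. Apply Proposition \ref{prop_fit} at scale $Nr'$ with $\Lambda=5C_1$. The resulting capsule $(\eps/10)$-fits at all scales between $r'/N$ and $Nr'$. By Lemma \ref{lem_persist} it is $20\eps$-flat at all these scales, and in particular its axis passes at distance $o(r'/N)$ from the origin. If $C_1$ is large enough, then Proposition \ref{prop_flat}, applied at scale $2r'$ around the nearest point on the axis, shows that the capsule is $(\eps/10)$-flat at scale $r'$. Hence $\eps(Nr)\leq\eps/5$. Iterating, we find a $C_2$ such that for large $r$ we have
\[
\eps(r)<C_2/\log r.
\]

Now apply Proposition \ref{prop_fit} at a large dyadic scale $R$, with $\eps=C_2/\log R$ and $\Lambda=3C_2$. This gives capsules $v_R$ with
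\[
v^+-R^{-1}\leq v_R\leq v^-+R^{-1}\quad\textrm{in }B_R.
\]
By Lemma \ref{lem_persist} they are $(5C_2/\log r)$-flat at all dyadic scales $r_1\leq r\leq R$, where $r_1$ is independent of $R$. So their axes meet a fixed ball, and by Lemma \ref{lem_reg} they are locally uniformly Lipschitz. They are bounded at any point where $v^+=v^-$. A subsequential limit for $R\to\infty$ is the desired solution.
\end{proof}

\section{Ancient cylindrical flows with fast, slow or mixed convergence}

Throughout this section, $v$ and $\tilde v$ are regular solutions on $\R^{n+1}$ that vanish at the origin and are $(C/\log r)$-flat at all large scales. Constants may depend on them. We take $\rho=|\tau|^{1/10}$, so that Lemma \ref{lem_modes} applies with $\eps=1/|\tau|$ for $\tau\ll0$.

\subsection{Growth of differences}

We begin with a three annulus argument in the style of Simon. Set $N(r)=\sup_{B_r}|v-\tilde v|$.

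\begin{lemma}[growth rates]\label{lem_growth}
If $v\neq\tilde v$, then there is a $d\in\{1,2\}$ such that $N(\lambda r)\leq C\lambda^{d+1/2}N(r)$ for all $\lambda\geq1$ and large $r$. As $r\to\infty$, the functions $(v-\tilde v)(r\,\cdot)/N(r)$ subconverge locally uniformly, and all limits are nonzero homogeneous caloric polynomials of degree $d$. In particular, $N(r)=r^{d+o(1)}$.
\end{lemma}

\begin{proof}
For large $r$ we have $c\leq N(r)\leq Cr^2/\log r$. So \eqref{eq_threshold} holds with $\delta=N(r)/r^2$ and $\eps=C/\log r$. By Proposition \ref{prop_lin} the functions in question subconverge in $B_1$ to caloric functions $h$ with $h(0)=0$ and $|h|\leq1$.

Let $d\in\{1,2\}$ and let $\varrho$ be small. By Taylor's theorem, $h$ differs from a polynomial of degree at most $d$ by at most $C|x|^{d+1}$. Hence, if $M:=\sup_{B_\varrho}|h|\geq\varrho^{d+1/2}$, then
\[
\sup_{B_{\varrho^2}}|h|\geq c\varrho^dM-C\varrho^{2d+2}\geq2\varrho^{d+1/2}M.
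\]
Consequently, for large $r$ the inequality $N(r)\leq\varrho^{-d-1/2}N(\varrho r)$ implies the same inequality with $\varrho r$ in place of $r$. Along $r=\varrho^{-i}$ it therefore either holds for all large $i$ or fails for all large $i$. For $d=2$ it holds, since $N(r)\leq Cr^2$. Let $d$ be the smallest value for which it holds. This gives the bound for $N(\lambda r)$. Thus the limits exist on $\R^{n+1}$, and are nonzero caloric polynomials of degree at most $d$ that vanish at the origin. If $d=2$, then we also have $N(\lambda r)\geq c\lambda^{3/2}N(r)$, so the limits have no linear part.
\end{proof}

In particular, Lemma \ref{lem_modes} applies with $S=N(r)/r^2$. This quantity is comparable to $|\beta|$ if $d=1$, and to $|B|$ if $d=2$.

\begin{proposition}[spectral quantization]\label{prop_quant}
There is an orthogonal projection $P$ of $\R^k$, of some rank $\ell$, such that
\begin{equation}\label{eq_quant}
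Q=\frac{P}{a|\tau|}+O(|\tau|^{-3/2}).
\end{equation}
Moreover, locally uniformly and smoothly off the axis, we have
\begin{equation}\label{eq_blowdown}
\lim_{r\to\infty}\frac{\log r}{r^2}(v-v_0)(rx)=-\frac{|Py|^2-a\ell s^2}{4a}.
\end{equation}
\end{proposition}

\begin{proof}
The matrix $\Xi=a|\tau|Q$ is bounded. By \eqref{eq_Q}, in terms of $\sigma=\log|\tau|$ it satisfies
\[
\tfrac{d}{d\sigma}\Xi=\Xi-\Xi^2+O(e^{-\sigma}).
\]
Its eigenvalues satisfy the corresponding scalar equation. Any bounded solution of that equation tends to the repelling point $0$ or to the attracting point $1$, and linearizing there shows that the rate is $O(e^{-\sigma/2})$. Hence $\Xi-\Xi^2=O(e^{-\sigma/2})$, and integrating gives \eqref{eq_quant}. By Proposition \ref{prop_lin}, the functions on the left of \eqref{eq_blowdown} subconverge to caloric functions bounded by $C|x|^2$. These are homogeneous quadratic polynomials, and \eqref{eq_quant} with $|\tau|=2\log r$ identifies them.
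\end{proof}

Suppose $v$ and $\tilde v$ have the same projection $P$, and set $\gamma=e^{-\tau/2}\beta$. If $d=1$, then \eqref{eq_beta} and \eqref{eq_quant} give
\begin{equation}\label{eq_gamma}
\gamma'=\frac{P\gamma}{|\tau|}+O(|\tau|^{-3/2}|\gamma|).
\end{equation}
An important example is $\tilde v=v(\cdot+\xi)-v(\xi)$ with $\xi\in\R^k$. Here $N(r)\leq Cr$ by Lemma \ref{lem_reg}, so either $\tilde v=v$ or $d=1$. The profile of $\tilde v$ arises from $u$ by a translation by $e^{\tau/2}\xi$ and a time shift of size $O(e^\tau)$. Taylor expansion therefore gives
\begin{equation}\label{eq_transl}
\gamma=Q\xi+O(|\tau|^{-2}).
\end{equation}

\begin{proposition}[translation or splitting]\label{prop_split}
There is a $b\in\ker P$ such that $v(x+\xi)=v(x)+b\cdot\xi$ for all $x\in\R^{n+1}$ and $\xi\in\ker P$.
\end{proposition}

\begin{proof}
Let $\xi\in\ker P$ and $\tilde v=v(\cdot+\xi)-v(\xi)$. If $\tilde v\neq v$, then $\gamma\neq0$ for $\tau\ll0$, and integrating \eqref{eq_gamma} gives $|\gamma|\geq c/|\tau|$. However, \eqref{eq_transl} and \eqref{eq_quant} give $|\gamma|\leq C|\tau|^{-3/2}$. Hence $v(x+\xi)=v(x)+v(\xi)$. In particular, $v$ is additive and continuous on $\ker P$, and thus linear there.
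\end{proof}

Choosing coordinates with $Py=y'$, we obtain $v=b\cdot y''+\bar v(y',s)$. Restricting \eqref{eq_blowdown} to $y''=0$ gives \eqref{eq_asympt}.

\subsection{Convexity and uniqueness}

\begin{proposition}[convexity]\label{prop_convex}
If $f$ is inverse-concave, then $v$ is concave.
\end{proposition}

\begin{proof}
View $\bar v$ as a function of $(y',z)$, and let $v^\sharp$ be $b\cdot y''$ plus the concave envelope of $\bar v$. We will show that $(v^\sharp,v)$ is a cylindrical pair. Theorem \ref{thm_sym} then gives $v^\sharp\leq v$, as desired.

By \eqref{eq_asympt}, the function $-\bar v$ grows superlinearly. We use \cite[Lemma 1 and Proposition 1]{ALL}, which say the following. To verify the subsolution inequality for the concave envelope, it suffices to consider superjets $(p,-N)$ with $N\geq0$. For such a jet and all small $\sigma>0$ there are convex weights $\lambda_i$ and limiting superjets $(p,-N_i)$ of $\bar v$, with $N_i\geq0$, such that
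\[
(N-\sigma N^2)(\xi,\xi)\leq\inf\Big\{\sum\lambda_iN_i(\xi_i,\xi_i):\sum\lambda_i\xi_i=\xi\Big\}.
\]
Extend these forms by zero in the $y''$-directions, and restrict $\xi$ and the $\xi_i$ to the hyperplane orthogonal to the full gradient. There $f(N_i)\leq1$, and the right hand side becomes the harmonic mean of the $N_i$. Inverse-concavity gives $f(N-\sigma N^2)\leq1$. So $v^\sharp$ is a subsolution.

Next, for every $\sigma>0$ we have $\bar v\leq-(1-\sigma)s^2/2+C_\sigma$. Since this bound is concave, $v^\sharp\leq v_0+o(|x|^2)$. It remains to show that $v^\sharp=v$ at far away points with $s\geq\sigma|x|$. Let $\bar v_r=r^{-2}\bar v(r\,\cdot)$, let $x=(y',z)$ be a unit vector with $s\geq\sigma$, and consider
\[
E(\xi)=\bar v_r(x+\xi)-\bar v_r(x)-\nabla\bar v_r(x)\cdot\xi.
\]
For $|\xi|\geq R$, with $R$ a large constant, \eqref{eq_asympt} and \eqref{eq_blowdown} give
\[
E(\xi)\leq-\frac{c|\xi|^2}{\log(r|\xi|)}+\frac{C|\xi|}{\log r}\leq0.
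\]
For $|\xi|\leq R$, the convergence in \eqref{eq_blowdown}, which is smooth near $x$, gives
\[
E(\xi)=-\frac{|\xi_z|^2}{2}-\frac{|\xi_y|^2-a\ell|\xi_z|^2+o(1)|\xi|^2}{4a\log r}\leq0.
\]
So for large $r$ the tangent plane at $x$ lies above $\bar v_r$, and the envelope agrees with $\bar v_r$ at $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By Lemma \ref{lem_pair} and Theorem \ref{thm_sym} we have $v^+=v=v^-$. Hence $\{t<v\}\subseteq\mathcal U\subseteq\mathcal K\subseteq\{t\leq v\}$. Since $\mathcal U$ is open and $\mathcal K$ is closed, this gives $M_t=\{v=t\}$. The remaining assertions are Propositions \ref{prop_quant}, \ref{prop_split} and \ref{prop_convex}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_unique}]
We may assume that $v(0)=\tilde v(0)=0$ and $v\neq\tilde v$. The difference $v-\tilde v$ is independent of $y''$, and so are the limits in Lemma \ref{lem_growth}.

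If $d=2$, it follows that $B-PBP=o(|B|)$. By \eqref{eq_B} and \eqref{eq_quant},
\[
(PBP)'=\frac{2}{|\tau|}PBP+O(|\tau|^{-3/2}|PBP|).
\]
Hence $\tau^2B$ converges to a nonzero matrix $B_\infty=PB_\infty P$. By Lemma \ref{lem_growth} this gives \eqref{eq_invariant} with $\mathsf B=-B_\infty/8\neq0$. The flows are not translates of each other, since in that case $N(r)\leq Cr$.

If $d=1$, then \eqref{eq_invariant} holds with $\mathsf B=0$. Here $\gamma-P\gamma=o(|\gamma|)$, so by \eqref{eq_gamma} the vector $|\tau|\gamma$ converges to a nonzero limit in the range of $P$. By \eqref{eq_transl}, replacing $\tilde v$ by $\tilde v(\cdot+\xi)-\tilde v(\xi)$ adds $P\xi/a$ to this limit. Choose $\xi$ such that the new limit is zero. The new difference is still $O(r^{3/2})$, so it cannot have $d=2$. By what we just showed, it cannot have $d=1$ either. Hence it vanishes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_necks}]
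If $\ell=0$, then by a dilation and a reflection we can arrange $b\in\{0,1\}$, and Theorem \ref{thm_unique} applies. Now let $\ell=1$. The profile of $\lambda^{-2}v(\lambda\,\cdot)$ is $u(\cdot,\tau-2\log\lambda)$. By \eqref{eq_Q} and \eqref{eq_quant}, its difference from $v$ satisfies $\tau^2B\to2a^{-1}\log\lambda$. So, given two ovals, we can dilate one of them to arrange $\mathsf B=0$.
\end{proof}

\begin{remark}[Brakke flows]\label{rem_brakke}
Let $f=H/m$, which is the mean curvature flow up to a time change, and consider a Brakke flow as in Theorem \ref{thm_BL}. Its blowdowns converge smoothly by the local regularity theorem, and its support satisfies the avoidance principle \cite[Section 10]{Ilm}. As in Lemma \ref{lem_pair}, the last and first time at which a point lies in the support form a cylindrical pair. Since Theorem \ref{thm_sym} does not require $v^-\leq v^+$, the support lies in $\{v=t\}$, with $v$ concave and as in Theorem \ref{thm_main}. This convex flow sweeps out all of space, so it is smooth before its extinction time and noncollapsed \cite{XJWang,BN}. We thus recover Theorem \ref{thm_BL}.
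\end{remark}

\end{document}
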